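\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{thrm}{Positivity}
\renewcommand{\thethrm}{\Alph{thrm}}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\f}{\mathbf f}
\newcommand{\B}{\mathbf B}
\newcommand{\Bi}{\mathbf B^{\imath}}
\newcommand{\Bd}{\dot{\mathbf B}}
\newcommand{\Bid}{\dot{\mathbf B}^{\imath}}
\newcommand{\U}{\mathbf U}
\newcommand{\Ui}{\mathbf U^{\imath}}
\newcommand{\Ud}{\dot{\mathbf U}}
\newcommand{\Uid}{\dot{\mathbf U}^{\imath}}
\newcommand{\E}{\mathbf E}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\T}{\mathcal T}
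\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\D}{\mathbb D}
\newcommand{\e}{\mathbf e}
\newcommand{\q}{\mathsf q}
\newcommand{\n}{\mathbf n}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ov}{\overline}
\newcommand{\xa}{\mathsf a}
\newcommand{\xb}{\mathsf b}
\newcommand{\xc}{\mathsf c}
\newcommand{\xd}{\mathsf d}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sg}{sg}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\pr}{pr}

\title[Positivity of $\imath$-canonical bases]{Positivity of $\imath$-canonical bases of quasi-split type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For quasi-split quantum symmetric pairs of arbitrary symmetric Kac--Moody type, we prove that the $\imath$-canonical basis is positive under the comultiplication, the imbedding into the quantum group, and the multiplication. On tensor products of highest weight modules it expands positively in the canonical basis. In type $ADE$ this last property singles out exactly the quasi-split pairs and the parameters that we use.
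\end{abstract}

\maketitle

\section*{Introduction}

Let $\U$ be the quantum group of a symmetric Cartan datum. Lusztig conjectured in \cite[25.4.2]{L93} that the canonical basis $\Bd$ of its modified form $\Ud$ has positive structure constants for the multiplication and the comultiplication. Fan and Li \cite{FL} proved the statement on the comultiplication in affine type $A$. The whole conjecture has recently been proved by Fang and He \cite{FH1,FH2}.

A quantum symmetric pair consists of $\U$ and a coideal subalgebra $\Ui$. Bao and Wang \cite{BW18,BW21} constructed an $\imath$-canonical basis $\Bid$ of the modified form $\Uid$, and $\imath$-canonical bases $\Bi(M)$ of tensor products $M$ of simple integrable highest weight modules. For quasi-split pairs of type AIII, flag varieties of classical type give positivity for the multiplication \cite{LW}, and for the comultiplication, the imbedding and the tensor space \cite{FL}. These results were extended to other modules in \cite{Bao} and to affine type AIII in \cite{FLLLW}. For rank one, see also \cite{Ch}. For pairs of diagonal type the question is Lusztig's conjecture.

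Wang \cite[\S9]{W} conjectured that such positivity properties hold for all split and quasi-split pairs of type $ADE$, with suitable parameters. Brundan, Wang and Webster \cite{BWW} have categorified $\Uid$ in all symmetric quasi-split types. To our knowledge, the basis that they obtain has not been identified with $\Bid$ in general, and the conjecture has remained open even for the split pairs of type $A$.

In this article we prove it, and we do so for every symmetric Cartan datum $(I,\cdot)$ and every diagram involution $\tau$, including $\tau=\mathrm{id}$. Apart from its Cartan part, $\Ui$ is generated by the elements $B_i=F_i+v^{s_i}E_{\tau i}K_i^{-1}$, where the integers $s_i$ satisfy
\begin{equation}\label{par}
s_i+s_{\tau i}=-\,i\cdot\tau i\quad\text{for all } i,\qquad s_i\geq 0\quad\text{if }\tau i\neq i .
\end{equation}
Let $X$ and $X_\imath$ be the weight lattices of $\U$ and $\Ui$.

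\begin{thrm}[Theorem \ref{thm-AB}]
Let $a\in\Bid$, $\zeta'\in X_\imath$ and $\zeta''\in X$. If
$\Delta(a)(1_{\zeta'}\otimes 1_{\zeta''})=\sum_{b\in\Bid,\,c\in\Bd}n_a^{b,c}\,b\otimes c$,
then $n_a^{b,c}\in\N[v,v^{-1}]$.
\end{thrm}

\begin{thrm}[Theorem \ref{thm-AB}]
Let $a\in\Bid$ and $\zeta''\in X$. If $a1_{\zeta''}=\sum_{c\in\Bd}g_{c,a}\,c$, then $g_{c,a}\in\N[v,v^{-1}]$.
\end{thrm}

\begin{thrm}[Theorem \ref{thm-tensor}]
For any tensor product $M$ of simple integrable highest weight modules, $\Bi(M)$ lies in the $\N[v^{-1}]$-span of the canonical basis $\B(M)$.
\end{thrm}

These extend to all types the three statements with the same names in \cite{FL}. We also obtain the following, together with the positivity of the bilinear form (Corollary \ref{cor-form}).

\begin{thrm}[Theorems \ref{thm-mult}, \ref{thm-tensor}]
The structure constants of the multiplication in $\Bid$, and those of the action of $\Bid$ on $\Bi(M)$, belong to $\N[v,v^{-1}]$.
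\end{thrm}

One might hope for the same results for all Satake diagrams and all parameters in $\pm v^{\Z}$. Theorem \ref{thm-sharp} shows that this is false. For a quasi-split pair, Positivity C forces (\ref{par}). For a connected Dynkin diagram of type $ADE$, it fails as soon as the Satake diagram has both black and white vertices. Throughout, the second family of parameters $\kappa_i$ of \cite{BW21} is zero. We do not treat the normalization $\kappa_i=1$, which is used in \cite[\S5]{FL}.

The proof rests on a geometric model of the $\imath$-canonical basis. We consider pairs $(x,\phi)$, where $x$ is a quiver representation and $\phi$ is an alternating form, possibly degenerate, on the underlying space. Self-dual quiver representations, as in \cite{E,VV}, require an orientation that is reversed by $\tau$, and there is none if two fixed vertices are joined by a single edge. For edges that are not reversed, we replace the equation of self-duality by an Artin--Schreier sheaf. Verdier duality, read on the strata where $\phi$ has constant rank, then produces the quasi-$K$-matrix. In infinite type this involves perverse sheaves outside Lusztig's class, and we show that they disappear on suitable Demazure modules.

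Several ideas are taken from earlier work. The interpretation of the comultiplication as a hyperbolic localization \cite{B03} follows \cite{FL}. The approximation by Demazure modules and the passage to a larger Cartan datum follow \cite{FH1}. Our deduction of the multiplication from the comultiplication adapts the argument of \cite{FH2}.

Sections \ref{sec-pre} and \ref{sec-hall} are preparatory, and Section \ref{sec-geo} constructs the model. Section \ref{sec-comult} treats simple modules and the comultiplication. Section \ref{sec-mult} treats the multiplication and tensor products. Section \ref{sec-sharp} contains the converse.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Canonical and $\imath$-canonical bases}\label{sec-pre}

This section fixes the notation and states the algebraic results that we quote. We put $\A=\Z[v,v^{-1}]$. A \emph{positive} combination is one with coefficients in $\N[v,v^{-1}]$.

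\subsection{The quantum group}
Fix a Cartan datum with $i\cdot i=2$ for all $i$, an involution $\tau$ of it, and an $X$-regular and $Y$-regular root datum to which $\tau$ extends. We use the notation $\f,\theta_i,r,r_i,{}_ir,x^{\pm},\omega,\Theta,\B$ of \cite{L93}. In particular
\[
\Delta(E_i)=E_i\otimes 1+K_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i .
\]
We write $r^{(k)}:\f\to\f^{\otimes k}$ for the iterate of $r$. For dominant $\la$, let $\La_\la$ and ${}^\omega\La_\la$ be the simple modules with highest vector $\eta_\la$ and lowest vector $\xi_{-\la}$. Let $\eta_{w\la}\in\B(\La_\la)$ be the extremal vectors. The notation $\la\gg0$ means that all $\langle i,\la\rangle$ are large. We need two facts.
\begin{itemize}
\item[(F1)] \cite[25.2.1]{L93} The nonzero vectors $c(\xi_{-\mu}\otimes\eta_\nu)$, $c\in\Bd$, are distinct and form the canonical basis of ${}^\omega\La_\mu\otimes\La_\nu$. A given $c\in\Bd\cap\Ud1_\zeta$ gives a nonzero vector if $\nu-\mu=\zeta$ and $\mu,\nu\gg0$.
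\item[(F2)] \cite[Lemma 8.2.1]{Ka} For $b\in\B$ we have $b^+\eta_{w\la}\in\B(\La_\la)\cup\{0\}$.
\end{itemize}
The Demazure modules $\U^+\eta_{w\la}$ increase with the Bruhat order and exhaust $\La_\la$.

\subsection{The coideal subalgebra}
Assume (\ref{par}). The algebra $\Ui$ is generated by the $B_i$ and the $K_\mu$ with $\tau\mu=-\mu$. It satisfies $\Delta(\Ui)\subset\Ui\otimes\U$. Put
\[
X_\imath=X/\{\la+\tau\la\mid\la\in X\},\qquad \cS=\{\delta+\tau\delta\mid\delta\in\N[I]\}.
\]
We write $\bar\la$ for the class of $\la$ in $X_\imath$, and $\beta\preceq\nu$ if $\nu-\beta\in\cS$.

The quasi-$K$-matrix \cite{BW18,BK,BW21} is the unique series $\Upsilon=\sum_\mu\Upsilon_\mu$, with $\Upsilon_\mu\in\U^+_\mu\cong\f_\mu$, such that $\Upsilon_0=1$ and $B_i\Upsilon=\Upsilon\ov{B_i}$ for all $i$. Its inverse is $\ov\Upsilon$. Comparing the coefficients of $K_i$ in $\ov\Upsilon B_i=\ov{B_i}\,\ov\Upsilon$ by means of \cite[3.1.6]{L93}, we get
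\begin{equation}\label{rec}
r_i(\ov\Upsilon_{\mu+i+\tau i})=v^{\mu\cdot i-s_i}(v-v^{-1})\,\theta_{\tau i}\ov\Upsilon_\mu\qquad(\mu\in\Z[I]).
\end{equation}
This recursion determines $\Upsilon$, and it shows that $\Upsilon_\mu=0$ unless $\mu\in\cS$.

The following facts are from \cite[\S\S6--7]{BW21}.
\begin{itemize}
\item[(F3)] Let $M$ be a tensor product of modules $\La_\la$, with the bar involution and the canonical basis of \cite{BW16}. The involution $\psi_\imath(m)=\Upsilon\ov m$ commutes with the $B_i$. For $m\in\B(M)$ there is a unique $\psi_\imath$-invariant element $m^\imath\in m+v^{-1}\Z[v^{-1}]\B(M)$. These elements form the basis $\Bi(M)$.
\item[(F4)] For $\zeta\in X_\imath$, the space $\Uid1_\zeta$ has a basis $\{b_\zeta^\imath\mid b\in\B\}$ such that $b^\imath_\zeta\eta_\la=(b^-\eta_\la)^\imath$ whenever $\bar\la=\zeta$ and $\la\gg0$. These elements are bar invariant and preserve the integral form of $\Ud$. They form $\Bid$.
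\end{itemize}
We set $0^\imath=0$. Since $\Upsilon-1$ raises weights, a look at a minimal weight gives
\begin{equation}\label{uniq}
z,z'\in v^{-1}\Z[v^{-1}]\B(M),\quad \psi_\imath(z)=z'\quad\Longrightarrow\quad z=z'=0 .
\end{equation}

\subsection{The double}\label{double}
The \emph{double} of $(I,\tau)$ is $I\times\{1,2\}$, with the involution $(i,1)\leftrightarrow(\tau i,2)$ and all parameters $s$ equal to $0$. Its generators $B$ are
\[
F_{\tau i}\otimes1+K_{\tau i}^{-1}\otimes E_i=(\omega\tau\otimes1)\Delta(E_i),\qquad
1\otimes F_i+E_{\tau i}\otimes K_i^{-1}=(\omega\tau\otimes1)\Delta(F_i).
\]
Hence its quasi-$K$-matrix is $(\omega\tau\otimes1)\Theta$. Let $\La'_\la\cong{}^\omega\La_{\tau\la}$ be the twist of $\La_\la$ by $\omega\tau$. Then the $\imath$-canonical basis of the simple module $\La_\la\boxtimes\La_\mu$ of the double is Lusztig's canonical basis of $\La'_\la\otimes\La_\mu$.

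\section{Hall algebras and Demazure modules}\label{sec-hall}

In this section we let all equivariant perverse sheaves on the representation spaces of a quiver act on extremal vectors. The involution plays no role yet.

\subsection{Grothendieck groups}\label{groth}
All varieties are defined over finite fields of a fixed odd characteristic $p$. We fix $p^{1/2}\in\ov{\mathbb Q}_\ell$ and a nontrivial character of $\mathbb F_p$. Composed with the trace, it gives a character $\e$ of each $\mathbb F_q$.

Let $\mathsf K(Z)$ be the direct limit over $q$ of the Grothendieck groups of mixed complexes on $Z/\mathbb F_q$. A class is determined by its trace functions \cite[1.1.2]{La}, so we write classes as functions, with sums standing for direct images with compact support. Let $v$ act as $[-1](-\frac12)$, that is, as $-q^{1/2}$ on functions.

A \emph{pure simple} is a geometrically simple perverse sheaf that is pure of weight $0$. By \cite[\S5]{BBD}, the pure simples form an $\A$-basis of $\mathsf K(Z)$, and the class of a pure complex of weight $0$ is a positive combination of them. We call such combinations \emph{positive classes}. Let $\wt:\mathsf K(\mathrm{pt})\to\A$ be the $\A$-algebra homomorphism that sends each pure simple to $1$.

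Let a connected group $G$ act on $Z$, and let $\sigma:G\times Z\to\mathbb A^1$ vanish on $1\times Z$. If a class satisfies $f(gz)=\e(\sigma(g,z))f(z)$, then so does each pure simple that occurs in it. Indeed, each side is an operation that takes distinct simple perverse sheaves to distinct shifted simple perverse sheaves on $G\times Z$, and restricts to the identity on $1\times Z$.

Let $\mathbb G_m$ act linearly on a vector space $Z=Z^-\oplus Z^0\oplus Z^+$, decomposed according to the signs of the weights. Put
\[
\sg Z=\dim Z^+-\dim Z^-,\qquad (\Res^\pm f)(z)=\sum_{z'\in Z^\pm}f(z+z')\quad(z\in Z^0).
\]
Braden's theorem \cite[Theorems 1 and 8]{B03} says that, on $\mathbb G_m$-invariant classes, the maps $\Res^\pm$ preserve positivity and are interchanged by Verdier duality.

\subsection{The Hall algebra}
Let $Q=(I,\Omega)$ be a quiver without oriented cycles, with $-i\cdot j$ arrows between distinct vertices $i$ and $j$. An arrow $h$ goes from $h'$ to $h''$. For $I$-graded spaces $V$ and $W$, put
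\[
\Hom_\Omega(V,W)=\bigoplus_{h\in\Omega}\Hom(V_{h'},W_{h''}),\qquad \E_V=\Hom_\Omega(V,V),\qquad G_V=\prod_i\mathrm{GL}(V_i).
\]
The Euler form $\langle\alpha,\beta\rangle_Q=\sum_i\alpha_i\beta_i-\sum_h\alpha_{h'}\beta_{h''}$ satisfies $\langle\alpha,\beta\rangle_Q+\langle\beta,\alpha\rangle_Q=\alpha\cdot\beta$. For $\dim V=\nu$, let $\cH_\nu$ be the module of $G_V$-invariant classes on $\E_\nu=\E_V$. The sum $\cH=\bigoplus\cH_\nu$ is an algebra under
\[
(y*y')(x)=v^{-\sum_i\alpha_i\beta_i-\sum_h\alpha_{h'}\beta_{h''}}\sum_Wy(x|_{V/W})\,y'(x|_W)\qquad(y\in\cH_\alpha,\ y'\in\cH_\beta),
\]
where $W$ runs over the $x$-stable subspaces of dimension $\beta$. If $V=V^1\oplus\dots\oplus V^k$ with $\dim V^a=\gamma_a$, and $\mathbb G_m$ acts on the $V^a$ with increasing weights, we set
\[
r^{(k)}(y)_{\gamma_1,\dots,\gamma_k}=v^{\sum_{a<b}\langle\gamma_a,\gamma_b\rangle_Q}\Res^+y .
\]
This lies in the Hall algebra of $k$ disjoint copies of $Q$. Let $r_i$ be the part of $r^{(2)}$ with $\gamma_2=i$. The constant functions $\theta_i=1\in\cH_i$ satisfy the Serre relations, $r^{(2)}$ is coassociative, and
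\begin{equation}\label{der}
r_i(y*y')=y*r_i(y')+v^{i\cdot|y'|}r_i(y)*y' ;
\end{equation}
see \cite{R,G}. Let $\D$ denote Verdier duality followed by the pullback along $x\mapsto\sqrt{-1}\,x$. The \emph{Lusztig sheaves} are the geometric simple constituents of the monomials in the $\theta_i$. They correspond to $\B$ by \cite[13.2.11, 14.4]{L93}.

\begin{lem}\label{lem-pi}
There is a unique graded $\A$-linear map $\pi:\cH\to\f$ such that
\[
r_{i_1}\cdots r_{i_n}\pi(y)=\wt(r_{i_1}\cdots r_{i_n}y)\qquad\text{for } y\in\cH_{i_1+\dots+i_n}.
\]
It is an algebra homomorphism, it commutes with $r^{(k)}$, and $\pi(\D y)=\ov{\pi(y)}$. If a pure simple $L$ is geometrically the Lusztig sheaf of $b\in\B$, then $\pi(L)=b$.
\end{lem}

\begin{proof}
Up to a nonzero factor depending only on $|y|$, the class $r_{i_1}\cdots r_{i_n}y$ equals $\sum_xy(x)(\theta_{i_1}*\dots*\theta_{i_n})(x)$. So the right-hand sides define a linear form on $\f_{|y|}$. Since Lusztig's bilinear form is nondegenerate, $\pi(y)$ exists and is unique. Multiplicativity follows from (\ref{der}) by induction on the degree. Compatibility with $r^{(k)}$ follows from coassociativity. Braden's theorem gives
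\[
\D(r_{i_1}\cdots r_{i_n}y)=v^{-\sum_{a<b}i_a\cdot i_b}\,r_{i_n}\cdots r_{i_1}\D y ,
\]
and the bar involution of $\f$ satisfies the same identity. Hence $\pi(\D y)=\ov{\pi(y)}$.

If $y$ is pure of weight $0$, then so is $r_{i_1}\cdots r_{i_n}y$, and its image under $\wt$ is its Poincar\'e polynomial. Thus $\pi(y)$ depends, additively, only on the underlying geometric complex. As $\pi$ sends monomials to monomials, it agrees with Lusztig's isomorphism on the Lusztig sheaves.
\end{proof}

\subsection{Demazure modules}
A Weyl group element $w$ is \emph{adapted} if it has a reduced word $(i_1,\dots,i_l)$ in which each $i_a$ is a sink of the quiver obtained from $Q$ by reflecting at $i_1,\dots,i_{a-1}$. Every element lies below an adapted one in the Bruhat order. Indeed, one can take the longest element on each Dynkin component \cite{L90}, and a high power of the adapted Coxeter element on each other component \cite{KP}.

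For adapted $w$, the reflection functors \cite{BGP} give absolutely indecomposable representations $M_1,\dots,M_l$ with the following standard properties. We have $\Ext^1(M_a,M_b)=0$ for $a\le b$. Write a representation as $M'\oplus M''$, where $M'$ is a sum of copies of the $M_a$ and $M''$ has no such summand. Then
\begin{equation}\label{tors}
\Hom(M'',M')=0,\qquad \Ext^1(M',M'')=0,\qquad w^{-1}\dim M''\in\N[I].
\end{equation}
The condition $M''=0$ defines an open subset $\E^w_\nu$ of $\E_\nu$.

\begin{prop}\label{prop-dem}
Let $w$ be adapted and $\la$ dominant. The map
\[
\rho:\cH\to\La_\la,\qquad \rho(y)=\pi(y)^+\eta_{w\la},
\]
sends every pure simple to $\B(\La_\la)\cup\{0\}$.
\end{prop}

\begin{proof}
Suppose first that the pure simple $L$ vanishes on $\E_\nu^w$. By (\ref{tors}), $M''$ is a canonical subrepresentation of $M'\oplus M''$, and all extensions of $M'$ by $M''$ split. Hence $L$ is a finite sum of products $1_{M'}*y$. Here $1_{M'}$ is the characteristic function of an orbit, and $y\in\cH_\gamma$ is supported on representations of the form $M''\neq0$. Since $w^{-1}(w\la+\gamma)>\la$, the element $w\la+\gamma$ is not a weight of $\La_\la$. So $\pi(y)^+\eta_{w\la}=0$, and $\rho(L)=0$.

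Otherwise $L$ is geometrically the intersection complex of the orbit of some $\bigoplus M_a^{n_a}$, because $\E^w_\nu$ has finitely many orbits and their stabilizers are connected. The constant sheaf on any $\E_\gamma$ is a monomial in divided powers, as $Q$ is acyclic. Consider the product of these constant sheaves for $\gamma=n_1\dim M_1,\dots,n_l\dim M_l$. By the vanishing of $\Ext^1(M_a,M_b)$, its support is the closure of our orbit. So $L$ is a Lusztig sheaf, and we conclude by Lemma \ref{lem-pi} and (F2).
\end{proof}

Conversely, by (F2), each element of $\B(\La_\la)$ equals $\rho(L)$ for some adapted $w$ and some pure simple $L$. The map $\rho$ vanishes in almost all degrees, so it extends to $\widehat\cH=\prod\cH_\nu$.

\section{Quiver representations with an alternating form}\label{sec-geo}

In this section we realize the $\imath$-canonical basis of a Demazure module by intersection complexes. The main computation is Proposition \ref{prop-res}.

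\subsection{Quivers with involution}
We equip $Q$ with a partition $\Omega=\Omega_1\sqcup\Omega_2$, an involution $\tau$ of each part, and signs $\epsilon_h=\epsilon_{\tau h}$ for $h\in\Omega_2$. We require the following.
\begin{itemize}
\item If $h:i\to j$ is in $\Omega_1$, then $\tau h:\tau i\to\tau j$. If it is in $\Omega_2$, then $\tau h:\tau j\to\tau i$.
\item If there are arrows $i\to\tau i$, then they lie in $\Omega_2$ and are fixed by $\tau$. Among them, $s_i$ have sign $1$ and $s_{\tau i}$ have sign $-1$.
\end{itemize}
Such a quiver exists by (\ref{par}). Order $I$ so that the $\tau$-orbits are intervals, orient the edges increasingly, and let $\Omega_2$ consist of the arrows within an orbit. Everything below applies to any acyclic quiver with this structure.

Let $\Phi_V$ be the space of alternating forms $\phi$ on $V$ such that $\phi(V_i,V_j)=0$ for $j\ne\tau i$. We also regard $\phi$ as the map $u\mapsto\phi(u,\cdot)$ from $V$ to $V^*$. Nondegenerate forms exist if and only if $\dim V\in\cS$. The forms whose radical has a given dimension vector make up one $G_V$-orbit, over any finite field. Put $\X_V=\E_V\times\Phi_V$, and define a closed subset $\Y_V\subset\X_V$ by the equations
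\[
\phi(x_hu,u')=\epsilon_h\,\phi(x_{\tau h}u',u)\qquad(h\in\Omega_2).
\]
If $\phi$ is nondegenerate, define adjoints by $\phi(xu,u')=\phi(u,x^*u')$. The equations then read $x_h^*=-\epsilon_hx_{\tau h}$, and they cut out a subspace $\E_V^\epsilon\subset\E_V$. The remaining arrows carry the quadratic form
\[
\q(x)=\tfrac12\sum_{h\in\Omega_1}\tr(x_{\tau h}^*x_h).
\]

\subsection{Admissible classes}
Let $\nu=\dim V$ and $\beta\preceq\nu$. Let $Z_\beta$ be the set of $(x,\phi)\in\Y_V$ such that the radical $W$ of $\phi$ has dimension $\beta$ and is $x$-stable. For $y\in\cH_\beta$, define a class on $\X_V$, supported on $Z_\beta$, by
\[
S_V(y)(x,\phi)=v^{\dim\E_\beta-\dim Z_\beta}\;y(x|_W)\;\e\bigl(\q(x|_{V/W})\bigr).
\]
We extend $S_V$ to $\widehat\cH$ by zero in the degrees $\beta\not\preceq\nu$.

The map from $Z_\beta$ to the stack of representations of dimension $\beta$ is smooth and surjective, with connected fibers. So $L\mapsto S_V(L)|_{Z_\beta}$ takes distinct pure simples to distinct pure simples. Let $\IC_V(L)$ be the intermediate extension to $\X_V$. On each other stratum on which $\phi$ has constant rank, it has perverse degrees $\le-1$ and weights $\le0$. Its class there therefore has coefficients in $v^{-1}\Z[v^{-1}]$.

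To describe the image of $S_V$, let $\T_V$ be the vector space of families $t_h:V^*_{\tau(h')}\to V_{h''}$, $h\in\Omega$, such that $t_{\tau h}=\epsilon_ht_h^T$ for $h\in\Omega_2$. It acts on $\X_V$ by $(x,\phi)\mapsto(x+t\phi,\phi)$, preserving $\Y_V$. Put
\[
\sigma(t,x,\phi)=-\sum_{h\in\Omega_1}\tr\bigl(t_{\tau h}^T\,\phi\,(x_h+\tfrac12t_h\phi)\bigr).
\]
A class $f$ on $\X_V$ is \emph{admissible} if it is $G_V$-invariant, is supported on $\Y_V$, and satisfies
\begin{equation}\label{adm}
f(x+t\phi,\phi)=\e(\sigma(t,x,\phi))f(x,\phi)\qquad(t\in\T_V).
\end{equation}
As before, $\D$ is Verdier duality followed by the pullback along $x\mapsto\sqrt{-1}\,x$. Each of these two operations changes the sign of $\sigma$, so $\D$ preserves admissibility.

\begin{lem}\label{lem-adm}
The map $S_V$ is a bijection from $\bigoplus_{\beta\preceq\nu}\cH_\beta$ onto the module of admissible classes. The $\IC_V(L)$ form a basis of this module. We have $\IC_V(L)=S_V(L+y)$, where $y$ is a combination of pure simples with coefficients in $v^{-1}\Z[v^{-1}]$.
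\end{lem}

\begin{proof}
Fix $\phi$, with radical $W$. On $\Y_V$ we have $x_hW\subset W$ for $h\in\Omega_2$. If $t\phi=0$, then $\sigma$ is linear in $t$. It vanishes for all such $t$ if and only if $x_hW\subset W$ for $h\in\Omega_1$. So an admissible function vanishes unless $W$ is $x$-stable.

For such $x$, the identity $(t\phi)^*=-t^T\phi$ on $V/W$ shows that $\sigma$ is the increment of $\q(x|_{V/W})$. Moreover, the elements $t\phi$ are exactly the $z\in\E_V$ with $zW=0$ and $(z,\phi)\in\Y_V$. Thus (\ref{adm}) says that $f\cdot\e(-\q(x|_{V/W}))$ depends only on $x|_W$. This proves the first assertion.

By Section \ref{groth}, the constituent $\IC_V(L)$ of $S_V(L)$ is admissible. The other assertions now follow from the bound on its restrictions to the strata.
\end{proof}

Define $\Gamma\in\widehat\cH$ by $\Gamma_\nu=\sum_{\phi\in\Phi_V}S_V(1)(\cdot,\phi)$. Grouping the forms according to their radicals, we find
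\begin{equation}\label{costalk}
S_V(y)(\cdot,0)=y_\nu,\qquad \sum_{\phi\in\Phi_V}S_V(y)(\cdot,\phi)=(\Gamma*y)_\nu .
\end{equation}

\subsection{Coproduct}
Let $\n=(n_1<\dots<n_k)$ be integers. Let $\mathbb G_m$ act on $V=V^1\oplus\dots\oplus V^k$ with weight $n_a$ on $V^a$. Then $\E_V^+=\bigoplus_{a<b}\Hom_\Omega(V^a,V^b)$, and $\Phi_V^+$ consists of the pairings between $V^a$ and $V^b$ with $n_a+n_b<0$.

Let $Q^\n$ be the disjoint union of copies of $Q$ indexed by the set $\{\pm n_a\}$, with the involution $(i,n)\mapsto(\tau i,-n)$, $(h,n)\mapsto(\tau h,-n)$. It is again a quiver with involution. Its parameters are the $s_i$ on the copy $0$, and $0$ on the other copies. The fixed locus $\X_V^0$ is the space $\X$ attached to $Q^\n$ and $V$. We mark the objects attached to $Q^\n$ by a superscript $\n$. Only dimension vectors supported on the copies $n_a$ will occur, and we write them as $\gamma=(\gamma_1,\dots,\gamma_k)$.

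Define integers
\begin{align*}
d(\alpha)&=\tfrac12\Bigl(\alpha\cdot\tau\alpha+\sum_i(s_i-s_{\tau i})\alpha_i\Bigr)\qquad(\alpha\in\Z[I]),\\
N_\n(\gamma)&=\sum_{a<b}\langle\gamma_a,\gamma_b\rangle_Q-\sum_{a<b,\ n_a+n_b<0}\gamma_a\cdot\tau\gamma_b-\sum_{n_a<0}d(\gamma_a).
\end{align*}
By (\ref{par}) we have
\begin{equation}\label{incr}
d(\alpha+\tau i)-d(\alpha)=\alpha\cdot i-s_i .
\end{equation}
For $y\in\widehat\cH$, define $R_\n(y)\in\widehat\cH^\n$ by
\[
R_\n(y)_\gamma=v^{N_\n(\gamma)}\,(\Res^+S_W(y))(\cdot,0),\qquad \dim W=\gamma .
\]

\begin{prop}\label{prop-res}
We have $v^{N_\n(\dim V)}\Res^+S_V(y)=S_V^\n(R_\n(y))$.
\end{prop}

\begin{proof}
The weight zero parts of $G_V$ and $\T_V$ preserve $\X_V^0\oplus\X_V^+$ and commute with the projection to $\X_V^0$. For $t$ of weight zero, $\sigma$ factors through this projection. Hence $\Res^+S_V(y)$ is admissible, and it equals $S^\n_V(y')$ for some $y'$.

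To compute $y'_\gamma$, write $V=W\oplus P$ compatibly with both gradings, where $\dim W=\gamma$. Fix a nondegenerate form $\phi_P\in\Phi_P^0$, and set
\[
\cN=(\Phi_V/\Phi_W)\oplus\Hom_\Omega(P,W)\oplus\E_P^\epsilon .
\]
The value of $S_V^\n(y')$ at $(\xa^0\oplus0,\,0\oplus\phi_P)$ is $v^{-\dim\cN^0}y'_\gamma(\xa^0)$. We shall prove
\begin{gather}
y'_\gamma=v^{\sg\cN}(\Res^+S_W(y))(\cdot,0),\label{stab}\\
N_\n(\dim V)+\sg\cN=N_\n(\gamma).\label{expo}
\end{gather}
Together these give the proposition.

\emph{Step 1: a product formula.} Let $\phi_W\in\Phi_W$ be arbitrary, with radical $W_0$. Write $x=\left(\begin{smallmatrix}\xa&\xb\\ \xc&\xd\end{smallmatrix}\right)$, with $\xb:P\to W$ and $\xc:W\to P$. A map $z:P\to W$ has an adjoint $z^*$, defined by $\phi_W(zu,u')=\phi_P(u,z^*u')$. So $\q(\xb)$ makes sense, and it is linear in $\phi_W$. Put $C=\Hom_{\Omega_1}(W,P)$. In the same way we define $\q(z)$ for $z=(z_h:P_{h''}\to W_{h'})_{h\in\Omega_1}$ in the dual space $C^*$.

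The radical of $\q$ on $C^*$ consists of the maps into $W_0$. The induced form on the quotient has rank $e=\dim\Hom_{\Omega_1}(W/W_0,P)$. It is split, because a decomposition of $P$ into two $I$-graded Lagrangians decomposes it into two isotropic subspaces. Completing the square, we get
\begin{equation}\label{gauss}
J(\xc):=q^{-\dim C}\sum_{z\in C^*}\e\bigl(z(\xc)-\q(z)\bigr)=
\begin{cases}v^{-e}\,\e(\q(\xc))&\text{if }\xc_hW_0=0\text{ for }h\in\Omega_1,\\0&\text{otherwise,}\end{cases}
\end{equation}
where $\q(\xc)$ is computed on $W/W_0$. On $V/W_0$, the form $\q$ is the sum of the contributions of the four blocks. The dimensions of the varieties $Z_{\dim W_0}$ for $V$ and for $W$ differ by $\dim\cN+e$. Therefore
\begin{equation}\label{prod}
S_V(y)(x,\phi_W\oplus\phi_P)=v^{-\dim\cN}\,S_W(y)(\xa,\phi_W)\;\e(\q(\xb)+\q(\xd))\;J(\xc)
\end{equation}
if $\xd\in\E_P^\epsilon$ and $\xb_h^*=-\epsilon_h\xc_{\tau h}$ for all $h\in\Omega_2$. Otherwise the left-hand side is zero.

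\emph{Step 2: proof of (\ref{stab}).} We sum $S_V(y)$ over $(\xa^0\oplus0,\,0\oplus\phi_P)+\X_V^+$. Each $\phi$ that occurs is nondegenerate on $P$. An element of the unipotent subgroup of $G_V$ of positive weights brings it to the form $\phi_W\oplus\phi_P$, where $\phi_W\in\Phi_W^+$ is its Schur complement. This does not change the sum over $x$. Each $\phi_W\in\Phi_W^+$ comes from $q^{\dim(\Phi_V/\Phi_W)^+}$ forms $\phi$.

Now apply (\ref{prod}). Since $\xb$, $\xd$ and $\phi_W$ have positive weights, we have $\q(\xb)=\q(\xd)=0$. The $\Omega_2$-components of $\xc$ are determined by $\xb$, and they have positive weights. Summing $J$ over $C^+$ restricts $z$ to the annihilator of $C^+$. This is the part of $C^*$ of weight $\ge0$, and $\q$ vanishes on it. Hence $\sum_{C^+}J=1$. The total sum is thus
\[
v^{-\dim\cN}q^{\dim\cN^+}(\Res^+S_W(y))(\xa^0,0),
\]
which gives (\ref{stab}).

\emph{Step 3: proof of (\ref{expo}).} Let $\delta=\dim P$. Let $\gamma^n$ and $\delta^n$ be the components of weight $n$, so that $\delta^{-n}=\tau\delta^n$. The definition of $N_\n$ gives
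\begin{align*}
N_\n(\gamma+\delta)-N_\n(\gamma)-N_\n(\delta)&=\sum_{l,n}\sgn(n-l)\langle\delta^l,\gamma^n\rangle_Q\\
&=-\sg\Hom_\Omega(P,W)-\sg\bigoplus_i\Hom(W_i,P_i),\\
N_\n(\delta)&=-\tfrac12\sg\E_P-\tfrac12\sum_{l<0}\sum_i(s_i-s_{\tau i})\delta^l_i .
\end{align*}
Using $\phi_P$, we have $\Phi_V/\Phi_W\cong\bigoplus_i\Hom(W_i,P_i)\oplus\Phi_P$. Also $\sg\Phi_P=0$, since $\Phi_P$ is self-dual. It remains to see that $N_\n(\delta)=-\sg\E_P^\epsilon$.

The $\Omega_1$-part of $\E_P$ is self-dual via $\q$, so it contributes nothing. A pair $h\ne\tau h$ in $\Omega_2$ contributes half as much to $\sg\E^\epsilon_P$ as to $\sg\E_P$. A fixed arrow $h:i\to\tau i$ contributes $P_i^*\otimes P_i^*$ to $\E_P$, and its symmetric or alternating part to $\E_P^\epsilon$. The value of $\sg$ on this part is
\[
\tfrac12\sg(P_i^*\otimes P_i^*)+\tfrac{\epsilon_h}2\sum_{l<0}(\delta_i^l-\delta^l_{\tau i}).
\]
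The signs of the arrows $i\to\tau i$ add up to $s_i-s_{\tau i}$. This proves the claim.
\end{proof}

\subsection{The quasi-$K$-matrix}
The map $R_\n$ depends only on $k$ and on the set of pairs $a\le b$ with $n_a+n_b<0$. It equals $r^{(k)}$ when this set is empty. Passing from $\n$ to $\n'=4\n-(1,\dots,1)$ adds the pairs with $n_a+n_b=0$. Summing Proposition \ref{prop-res} over $\Phi_V^0$ and using (\ref{costalk}), we obtain
\[
R_{\n'}(y)=v^{N_{\n'}(\gamma)-N_\n(\gamma)}\bigl(\Gamma^\n*R_\n(y)\bigr).
\]
Here and below, a power of $v$ depending on $\gamma$ is the operator that multiplies the component of degree $\gamma$ by this power. Taking $\n=(0,1,2)$ and then $\n=(-1,1,2)$ gives
\begin{equation}\label{wall}
R_{(-1,0,1)}(y)=v^{-\gamma_1\cdot\tau\gamma_2}\Bigl(\Gamma^{[12]}*v^{-d(\gamma_1)}\bigl(\Gamma^{[1]}*r^{(3)}(y)\bigr)\Bigr).
\end{equation}
In this formula $\Gamma^{[1]}$ is $\Gamma$ placed in the first copy of $Q$, and $\Gamma^{[12]}$ is the element $\Gamma$ of the double, placed in the first two copies. In the same way, the right-hand side with $r^{(2)}$ in place of $r^{(3)}$ is $R_{(-2,1)}(y)$.

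\begin{prop}\label{prop-gamma}
We have $\pi(\Gamma)=\ov\Upsilon$.
\end{prop}

\begin{proof}
Consider the component of $R_{(-2,1)}(1)$ of degree $(\gamma_1,\gamma_2)=(\mu+\tau i,\,i)$. A line carries no nonzero alternating form, so $\Phi^+=\Phi$ here. By definition, this component is
\[
v^{-\gamma_1\cdot\tau\gamma_2-d(\mu+\tau i)}\,r_i(\Gamma_{\mu+i+\tau i}).
\]
The component of $\Gamma^{[12]}$ of degree $(\tau i,i)$ is the constant $v^{-1}(q-1)=v-v^{-1}$. So by the formula for $R_{(-2,1)}$, our component also equals
\[
v^{-\gamma_1\cdot\tau\gamma_2-d(\mu)}(v-v^{-1})\,\theta_{\tau i}*\Gamma_\mu .
\]
By (\ref{incr}), $\pi(\Gamma)$ satisfies the recursion (\ref{rec}).
\end{proof}

\begin{prop}\label{prop-dual}
We have $\D S_V(y)=S_V(\D(\Gamma*y))$.
\end{prop}

\begin{proof}
By Lemma \ref{lem-adm}, $\D S_V(y)=S_V(y')$ for some $y'$. Given $\beta\preceq\nu$, write $V=W\oplus P$ with $\dim W=\beta$. Give $W$ the weight $1$ and $P$ the weight $0$. The fixed locus is $\E_W\times\X_P$. Consider its open subset on which the form on $P$ is nondegenerate. There, (\ref{costalk}) and (\ref{stab}), for this action and for its inverse, give
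\[
\Res^+S_V(y')=v^{\sg\cN}y'_\beta\boxtimes S_P(1),\qquad
\Res^-S_V(y)=v^{-\sg\cN}(\Gamma*y)_\beta\boxtimes S_P(1).
\]
On this open set $S_P(1)$ is fixed by $\D$. Braden's theorem now yields $y'_\beta=\D(\Gamma*y)_\beta$.
\end{proof}

\subsection{The $\imath$-canonical basis}
Fix a dominant $\la$ and an adapted $w$. The Demazure module $\U^+\eta_{w\la}$ is spanned by canonical basis elements and is stable under $\psi_\imath$. Give its vectors of weight $w\la+\beta$ the degree $\beta$. Let $m\mapsto[m]_\nu$ be the projection to the degrees $\beta\preceq\nu$. Its kernel is $\psi_\imath$-stable, so $\psi_\imath$ acts on its image, and (\ref{uniq}) remains valid there. On admissible classes, define
\[
\rho_V(S_V(y))=[\rho(y)]_\nu .
\]

\begin{thm}\label{thm-IC}
For every pure simple $L$ of degree $\preceq\nu$, we have $\rho_V(\IC_V(L))=[\rho(L)^\imath]_\nu$.
\end{thm}

\begin{proof}
Lemma \ref{lem-pi} and Propositions \ref{prop-gamma} and \ref{prop-dual} give $\rho_V\D=\psi_\imath\rho_V$. Let $z_L$ be the difference of the two sides. By Lemma \ref{lem-adm} and Proposition \ref{prop-dem}, its coefficients lie in $v^{-1}\Z[v^{-1}]$. We have $\D\IC_V(L)=\IC_V(\D L)$ and $\rho(\D L)=\ov{\rho(L)}=\rho(L)$. So $\psi_\imath(z_L)=z_{\D L}$, and $z_L=0$ by (\ref{uniq}).
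\end{proof}

\section{Positivity under the comultiplication}\label{sec-comult}

In this section we combine Theorem \ref{thm-IC} with the purity of hyperbolic localization.

\subsection{Positivity for simple modules}

\begin{thm}\label{thm-simple}
For $m\in\B(\La_\la)$, we have $m^\imath\in m+v^{-1}\N[v^{-1}]\B(\La_\la)$.
\end{thm}

\begin{proof}
Write $m=\rho(L)$. The components of $m^\imath$ have degrees $\nu\succeq|L|$. By Theorem \ref{thm-IC} and (\ref{costalk}), the component of degree $\nu$ is the image under $\rho$ of $\IC_V(L)(\cdot,0)$. This class is $\Res^+\IC_V(L)$ for $\n=(1)$, so it is positive. Now apply Proposition \ref{prop-dem}.
\end{proof}

\subsection{Coproduct on modules}
Let $\la_1,\la_2,\la_3$ be dominant, with sum $\la$. Put $\La_a=\La_{\la_a}$, and recall that $\La_1'\cong{}^\omega\La_{\tau\la_1}$.

\begin{thm}\label{thm-Xi}
There is a unique $\Ui$-linear map
\[
\Xi:\La_\la\to\La_2\otimes(\La_1'\otimes\La_3),\qquad\eta_\la\mapsto\eta_{\la_2}\otimes\xi_{-\tau\la_1}\otimes\eta_{\la_3}.
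\]
It sends each element of $\Bi(\La_\la)$ to a positive combination of $\Bi(\La_2)\otimes\B(\La_1'\otimes\La_3)$.
\end{thm}

\begin{proof}
Uniqueness holds because $\La_\la=\Ui\eta_\la$. Let $m\in\B(\La_\la)$, and choose an adapted $w$ and a pure simple $L$ with $m=\rho(L)$. Put $\mu_a=w\la_a$, and write the weights of $\La_a$ as $\mu_a+\gamma_a$ with $\gamma_a\in\Z[I]$. We build $\Xi$ out of three maps.

The first is the $\U$-linear map $\chi:\La_\la\to\La_1\otimes\La_2\otimes\La_3$ that matches the highest vectors. By \cite[3.1.5]{L93},
\[
\chi(x^+\eta_{w\la})=v^{\langle\gamma_2+\gamma_3,\mu_1\rangle+\langle\gamma_3,\mu_2\rangle}\,r^{(3)}(x)^+(\eta_{\mu_1}\otimes\eta_{\mu_2}\otimes\eta_{\mu_3})\qquad(x\in\f).
\]

Next, let $g=v^{-d(\gamma_1)-\langle\tau\gamma_1,\mu_1\rangle}$, an operator on $\La_1$. By (\ref{incr}) and (\ref{par}),
\[
gF_ig^{-1}=v^{s_i}F_iK_{\tau i},\qquad gE_{\tau i}g^{-1}=v^{s_i}E_{\tau i}K_i^{-1}.
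\]
Hence $g\ov{B_i}g^{-1}=\omega\tau(B_i)$, and $\mathcal K=g\ov\Upsilon:\La_1\to\La_1'$ is $\Ui$-linear. By the coideal property, so is $\mathcal K\otimes1\otimes1$.

The third is the commutativity isomorphism of \cite[32.1.5]{L93},
\[
\mathcal R=\mathrm{flip}\circ v^{-\gamma_1\cdot\tau\gamma_2-\langle\tau\gamma_1,\mu_2\rangle-\langle\tau\gamma_2,\mu_1\rangle}\circ\ov\Theta:\ \La_1'\otimes\La_2\to\La_2\otimes\La_1' .
\]
It is $\U$-linear, because $\ov\Theta$ intertwines $\Delta$ with $\ov\Delta$, and the power of $v$ conjugates $\ov\Delta$ to the opposite coproduct.

Since $\ov\Upsilon$ and $\ov\Theta$ fix the generating vectors, we have $(\mathcal R\otimes1)(\mathcal K\otimes1\otimes1)\chi=v^c\,\Xi$ for an integer $c$. In particular $\Xi$ exists.

Let $\n=(-1,0,1)$. Reordering the factors, identify the target of $\Xi$ with the simple module $\La_1\boxtimes\La_2\boxtimes\La_3$ attached to $Q^\n$. By Section \ref{double}, the basis in the statement becomes its $\imath$-canonical basis. Let $\rho^\n$ be the map of Proposition \ref{prop-dem} for the adapted element $(w,w,w)$. By Proposition \ref{prop-gamma}, $\pi(\Gamma^{[1]})$ acts as $\ov\Upsilon$ and $\pi(\Gamma^{[12]})$ acts as $\ov\Theta$.

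Now compare the composite above with (\ref{wall}). The operator $\ov\Upsilon$ preserves $\gamma_2$ and $\gamma_3$, and $\ov\Theta$ preserves $\gamma_2-\tau\gamma_1$ and $\gamma_3$. So all factors involving the $\mu_a$ can be moved to the left, and we get
\begin{equation}\label{Xi}
v^c\,\Xi(\rho(y))=v^{e(\gamma)}\rho^\n(R_\n(y)),\qquad
e(\gamma)=\langle\gamma_2-\tau\gamma_2,\mu_1\rangle+\langle\gamma_3-\tau\gamma_1,\mu_1+\mu_2\rangle .
\end{equation}
The monoid $\cS^\n$ consists of the vectors $(\delta,\delta'+\tau\delta',\tau\delta)$. So $e$ is constant on the cosets of $\Z\cS^\n$.

Fix a coset that meets the degrees of $\Xi(m^\imath)$. By (\ref{wall}) and (\ref{Xi}), its elements satisfy $\sum\gamma_a\in|L|+\Z\cS$. Choose $V=V^1\oplus V^2\oplus V^3$ with dimension in this coset and with $\dim V^a\ge\la_a-\mu_a$. Then the projections $[\cdot]$ in Theorem \ref{thm-IC}, for $Q$ and for $Q^\n$, discard nothing within the relevant cosets. Thus $\IC_V(L)=S_V(y)$ with $\rho(y)=m^\imath$.

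By Proposition \ref{prop-res} and Braden's theorem, $S_V^\n(R_\n(y))$ is a positive class. By Lemma \ref{lem-adm}, it is a positive combination of the $\IC_V^\n(L')$. Apply $\rho_V^\n$, and use Theorem \ref{thm-IC} for $Q^\n$ together with (\ref{Xi}). We find that the part of $\Xi(m^\imath)$ in our coset is a positive combination of the $\rho^\n(L')^\imath$.
\end{proof}

\subsection{Positivity for $\Uid$}

\begin{thm}\label{thm-AB}
Let $a\in\Bid$, $\zeta'\in X_\imath$ and $\zeta''\in X$. Then $\Delta(a)(1_{\zeta'}\otimes1_{\zeta''})$ is a positive combination of $\Bid\otimes\Bd$, and $a1_{\zeta''}$ is a positive combination of $\Bd$.
\end{thm}

\begin{proof}
For the first assertion we may assume that $a\in\Uid1_\zeta$ with $\zeta=\zeta'+\ov{\zeta''}$. Write the element as a finite sum $\sum n_a^{b,c}\,b\otimes c$. Choose $\la_1,\la_2,\la_3\gg0$ with $\bar\la_2=\zeta'$ and $\la_3-\tau\la_1=\zeta''$. Then $\bar\la=\zeta$, so $a\eta_\la\in\Bi(\La_\la)$, and
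\[
\Xi(a\eta_\la)=\sum n_a^{b,c}\;b\eta_{\la_2}\otimes c(\xi_{-\tau\la_1}\otimes\eta_{\la_3}).
\]
By (F1) and (F4), the vectors on the right are distinct basis elements. So Theorem \ref{thm-Xi} applies. For the second assertion, argue in the same way with $\la_2=0$.
\end{proof}

\section{Positivity under the multiplication}\label{sec-mult}

In this section we apply the preceding results to larger Cartan data $\tilde I\supset I$, following the strategy of \cite{FH1,FH2}. The module $\La_\la$, with its two bases and the operators $B_i$, depends only on the integers $\langle i,\la\rangle$. So we may choose the larger root datum to contain fundamental weights $\varpi_j$. If $\tilde\la$ agrees with $\la$ on $I$, then the inclusion $\La_\la\subset\tilde\La_{\tilde\la}$ respects both bases.

\subsection{A limit}
Let $a=b^\imath_\zeta$. Write $a=u1_\zeta$, where $u$ is a noncommutative polynomial in the $B_i$ with bar invariant coefficients. Let $y$ be a vector of weight $\mu$ in any $\U$-module, and let $x\in\f$ be homogeneous. By \cite[3.1.6]{L93},
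\begin{equation}\label{lim}
B_ix^-y=(\beta_ix)^-y+v^{s_i+i\cdot|x|-\langle i,\mu\rangle}\Bigl(x^-E_{\tau i}y-\frac{v^{-\langle\tau i,\mu\rangle}}{v-v^{-1}}\,r_{\tau i}(x)^-y\Bigr),
\end{equation}
where
\[
\beta_ix=\theta_ix+\frac{v^{s_i+2+\langle\tau i-i,\,\mu-|x|\rangle}}{v-v^{-1}}\;{}_{\tau i}r(x).
\]
The operators $\beta_i$ depend only on $\bar\mu$. Take $\bar\mu=\zeta$, and let $\jmath(a)\in\f$ be obtained by substituting $\beta_i$ for $B_i$ in $u$ and applying the result to $1$.

Limits are taken in $\mathbb Q((v^{-1}))$. As $\la$ tends to infinity within the class $\zeta$, formula (\ref{lim}) shows that the coordinates of $a\eta_\la$ tend to those of $\jmath(a)$. So Theorem \ref{thm-simple} gives
\begin{equation}\label{jmath}
\jmath(b_\zeta^\imath)\in b+v^{-1}\N[[v^{-1}]]\,\B .
\end{equation}
As in \cite{BW18}, define the bilinear form on $\Uid1_\zeta$ by $(a,a')=\lim(a\eta_\la,a'\eta_\la)$. By \cite[19.3.7]{L93} it equals $(\jmath(a),\jmath(a'))$. Then (\ref{jmath}) and \cite[14.4.13]{L93} give the following.

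\begin{cor}\label{cor-form}
For $a,a'\in\Bid\cap\Uid1_\zeta$, we have $(a,a')\in\delta_{a,a'}+v^{-1}\N[[v^{-1}]]$.
\end{cor}

\subsection{Positivity of products}

\begin{thm}\label{thm-mult}
For $a\in\Bid$ and $m\in\Bi(\La_\la)$, the vector $am$ is a positive combination of $\Bi(\La_\la)$. For $a,a'\in\Bid$, the product $aa'$ is a positive combination of $\Bid$.
\end{thm}

\begin{proof}
The second assertion follows from the first by taking $m=a'\eta_\la$ with $\la\gg0$. For the first, let $a=b^\imath_\zeta=u1_\zeta$ and $m=(b'^-\eta_\la)^\imath$. We may assume that $1_\zeta m=m$.

Let $N$ be a large integer for which there is $\mu\in X$ with $\langle i,\mu\rangle=N$ for all $i$. Adjoin two vertices $o$ and $o'=\tau o$, with
\[
o\cdot o'=0,\qquad i\cdot o=i\cdot o'=-N\quad(i\in I),\qquad s_o=s_{o'}=0 .
\]
Extend $\la$ by zero on $o$ and $o'$. In $\tilde\La=\tilde\La_{\la+2\varpi_o}$, with highest vector $\tilde\eta$, consider the vector
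\[
z=uF_o^{(2)}m=uB_o^2m/[2].
\]

\emph{Step 1: $z\in\Bi(\tilde\La)\cup\{0\}$ for large $N$.} For fixed $b_1,b_2\in\B$ and large $N$, the element $b_1\theta_o^{(2)}b_2$ belongs to the canonical basis of $\tilde\f$; compare \cite[Lemma 3.1]{FH2}. Indeed, the pairing of two words is a sum over matchings of their letters, in which a crossing of $i$ and $j$ contributes $v^{i\cdot j}$. The matchings in which a letter of $I$ crosses an $o$ contribute zero in the limit $N\to\infty$. So the norm of our element tends to $(b_1,b_1)(\theta_o^{(2)},\theta_o^{(2)})(b_2,b_2)$, which lies in $1+v^{-1}\Z[[v^{-1}]]$. A bar invariant positive combination of canonical basis elements with such a norm is a single basis element.

The weights of $F_o^{(2)}m$ exceed those of $m$ by $2N$ at each $i\in I$, and $E_i$ commutes with $F_o$. Iterating (\ref{lim}), we get
\[
z=\jmath(a)^-F_o^{(2)}m+\sum c_{b_1,b_2}\,b_1^-F_o^{(2)}b_2^-\tilde\eta .
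\]
The sum runs over a finite set independent of $N$, and $c_{b_1,b_2}\to0$ as $N\to\infty$. By (\ref{jmath}), for large $N$ the coordinates of $z-b^-F_o^{(2)}b'^-\tilde\eta$ lie in $v^{-1}\mathbb Q[[v^{-1}]]$. They also lie in $\A$, by the integrality in (F4). Since $z$ is $\psi_\imath$-invariant, (\ref{uniq}) gives $z=(b^-F_o^{(2)}b'^-\tilde\eta)^\imath$.

\emph{Step 2: recovering $am$.} Apply Theorem \ref{thm-Xi} to the larger datum, with $\la_2=\la$ and $\la_1=\la_3=\varpi_o$. Put $\xi=\xi_{-\varpi_{o'}}$ and $\eta=\eta_{\varpi_o}$. These vectors span trivial modules for the generators indexed by $I$. Hence $\Xi(m)=m\otimes\xi\otimes\eta$, and
\[
\Xi(z)=uB_o^2(m\otimes\xi\otimes\eta)/[2].
\]
This vector lies in the subspace in which no factor involves $E_o$ or $F_{o'}$. On that subspace, $\tilde\Upsilon$ on the first factor and $\tilde\Theta$ on the other two act as the $\Upsilon$ and $\Theta$ of $I$. So the subspace is spanned by elements of the basis of Theorem \ref{thm-Xi}, and each of these is homogeneous for the degrees in $o$ and $o'$ of all three factors.

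Let $\pr$ be the projection of this subspace onto the homogeneous component
\[
\La_\la\otimes\U E_{o'}\xi\otimes\U F_o\eta\;\cong\;\La_\la\otimes({}^\omega\La_\mu\otimes\La_\mu).
\]
It commutes with $u$. By Step 1, $\pr\Xi(z)$ is a positive combination of $\Bi(\La_\la)\otimes\B({}^\omega\La_\mu\otimes\La_\mu)$. We have
\[
\Delta(B_o)=B_o\otimes K_o^{-1}+1\otimes F_o+K_{o'}K_o^{-1}\otimes E_{o'}K_o^{-1},
\]
and $K_{o'}K_o^{-1}$ fixes $m$ in the first factor. The two mixed products of the last two terms contribute $v$ and $v^{-1}$. Therefore
\[
\pr\Xi(z)=u\,(m\otimes\xi_{-\mu}\otimes\eta_\mu).
\]
Finally, let $\delta:{}^\omega\La_\mu\otimes\La_\mu\to\mathbb Q(v)$ be the $\U$-linear map with $\delta(\xi_{-\mu}\otimes\eta_\mu)=1$ \cite[25.1.4]{L93}. By (F1), applied also to ${}^\omega\La_0\otimes\La_0$, it takes the values $0$ and $1$ on the canonical basis. So $am=(1\otimes\delta)\pr\Xi(z)$ is a positive combination of $\Bi(\La_\la)$.
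\end{proof}

\subsection{Positivity for tensor products}

\begin{thm}\label{thm-tensor}
Let $M=\La_{\la_1}\otimes\dots\otimes\La_{\la_k}$. Then $\Bi(M)\subset\N[v^{-1}]\B(M)$, and the elements of $\Bid$ act on $\Bi(M)$ with coefficients in $\N[v,v^{-1}]$.
\end{thm}

\begin{proof}
We first ignore $\tau$. We show by induction on $k$ that $M$ is a based subquotient of a simple module $\La^J_\la$, for some symmetric Cartan datum $J\supset I$. Suppose that this holds for $M$. Let $\mu$ be dominant, and extend it to a dominant weight for $J$. The quasi-$R$-matrices of $I$ and $J$ agree on $\La_\la^J\otimes\La_\mu$. So $M\otimes\La_\mu$ is a based subquotient of $\La^J_\la\otimes\La^J_\mu$.

Adjoin a vertex $o$ with $j\cdot o=-\langle j,\mu\rangle$ for $j\in J$, and put $\langle o,\la\rangle=0$. The part of $\La_{\varpi_o}$ of degree one in $o$ is $\La^J_\mu$. The imbedding $\La_{\la+\varpi_o}\to\La_\la\otimes\La_{\varpi_o}$ is based \cite[Proposition 2.11]{BW16}. Followed by a projection, it maps the part of $\La_{\la+\varpi_o}$ of degree one in $o$ to $\La^J_\la\otimes\La^J_\mu$, with $F_om\mapsto m\otimes\eta_\mu$ for $m\in\La^J_\la$. These vectors generate both sides, so the map is surjective and commutes with the bar involutions. Modulo $v^{-1}$, it sends the canonical basis elements to zero or to distinct tensor products of canonical basis elements. Hence it is based, and the induction is complete.

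Now adjoin to $J$ a new vertex $\tau j$ for each $j\in J\setminus I$. Set $\tau j\cdot i=j\cdot\tau i$ for $i\in I$. Set $\tau j\cdot\tau j'=j\cdot j'$, $\tau j\cdot j'=0$ and $s_j=s_{\tau j}=0$ for $j,j'\in J\setminus I$. Then $\La^J_\la$ is the part of a simple module $\tilde\La$ that has degree zero in the new vertices. The degrees of $\tilde\Upsilon$ are $\tau$-invariant, so $\tilde\Upsilon$ acts on $\La^J_\la$ as $\Upsilon$. Thus $\Bi(M)$ is the image of a subset of $\Bi(\tilde\La)$.

Moreover, let $u1_{\bar\mu}\in\Bid$, and let $\tilde\mu$ agree with $\mu$ on $I$. By (F4), $u1_{\ov{\tilde\mu}}$ belongs to the $\imath$-canonical basis for the larger datum. Both assertions now follow from Theorems \ref{thm-simple} and \ref{thm-mult} for $\tilde\La$.
\end{proof}

\section{Necessity of the hypotheses}\label{sec-sharp}

In this section the Cartan datum is still symmetric, but $(I_\bullet,\tau)$ is an arbitrary Satake diagram. As in \cite{BW18,BW21}, $\Ui$ contains $E_j$ and $F_j$ for $j\in I_\bullet$, and
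\[
B_i=F_i+\varsigma_iT_{w_\bullet}(E_{\tau i})K_i^{-1}\qquad(i\notin I_\bullet).
\]
We allow all parameters $\varsigma_i\in\pm v^{\Z}$ for which the $\imath$-canonical basis is defined in \cite{BW21}. When $I_\bullet=\emptyset$, this means that $\varsigma_{\tau i}=v^{-i\cdot\tau i}\,\ov{\varsigma_i}$, and that $\varsigma_i=\varsigma_{\tau i}$ if $i\cdot\tau i=0$.

\subsection{The converse to Positivity C}

\begin{thm}\label{thm-sharp}
Suppose that $\Bi(\La_\la)\subset\N[v^{-1}]\B(\La_\la)$ for all dominant $\la$.
\begin{enumerate}
\item If $I_\bullet=\emptyset$, then $\varsigma_i=v^{s_i}$, where the $s_i$ satisfy (\ref{par}).
\item If the Cartan datum is connected and of finite type, then $I_\bullet=\emptyset$ or $I_\bullet=I$.
\end{enumerate}
Here the root datum is assumed to contain fundamental weights.
\end{thm}

\begin{proof}
(1) Write $\varsigma_i=\varepsilon_iv^{s_i}$ with $\varepsilon_i=\pm1$. Then $s_i+s_{\tau i}=-i\cdot\tau i$. If $\tau i=i$, take $\langle i,\la\rangle=2$. Then
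\[
(F_i^{(2)}\eta_\la)^\imath=B_i^2\eta_\la/[2]=F_i^{(2)}\eta_\la+\varepsilon_iv^{-1}\eta_\la ,
\]
so $\varepsilon_i=1$. If $\tau i\ne i$, take $\langle\tau i,\la\rangle=1$ and $\langle i,\la\rangle=n$. The vector
\[
B_iB_{\tau i}\eta_\la=F_iF_{\tau i}\eta_\la+\varepsilon_iv^{-s_{\tau i}-n}\eta_\la
\]
is $\psi_\imath$-invariant. Taking $n$ large, we get $\varepsilon_i=1$. Suppose that $s_{\tau i}<0$. Then $i\cdot\tau i\neq0$, so $F_iF_{\tau i}\eta_\la\in\B(\La_\la)$ also for $n=0$. In that case $(F_iF_{\tau i}\eta_\la)^\imath=F_iF_{\tau i}\eta_\la-v^{s_{\tau i}}\eta_\la$, a contradiction.

(2) Suppose not. Then some white vertex $i$ is adjacent to a black one, and $\mu=i+w_\bullet\tau i$ has a black vertex $j$ in its support. The intertwining relation for $\Upsilon$ gives a recursion as in (\ref{rec}); see \cite[\S4]{BW18}. Namely, $r_k(\Upsilon)=0$ for black $k$. For white $k$, the element $r_k(\Upsilon_\nu)$ is a nonzero multiple of $\Upsilon_{\nu-k-w_\bullet\tau k}\,\ov{T_{w_\bullet}(E_{\tau k})}$.

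It follows that $\Upsilon_\mu\ne0$, and that the degrees of $\Upsilon$ lie in the monoid generated by the $k+w_\bullet\tau k$ with $k$ white. The element $\mu$ is indecomposable in this monoid, because the white part of each generator has height two.

Choose $\la$ so large that $x\mapsto x^+\eta_{w_0\la}$ is injective on $\f_\mu$. The component of $(\eta_{w_0\la})^\imath$ of weight $w_0\la+\mu$ is $\sum c_b\,b^+\eta_{w_0\la}$, with $b\in\B\cap\f_\mu$ and $c_b\in v^{-1}\N[v^{-1}]$. Since $\mu$ is indecomposable, $\psi_\imath$-invariance gives
\[
\sum_b(c_b-\ov{c_b})\,b=\Upsilon_\mu\neq0 .
\]
Let $\varphi=r_{i_1}\cdots r_{i_n}$, where $i_1+\dots+i_n=\mu$ and $i_n=j$. Then $\varphi(\Upsilon_\mu)=0$. On the other hand, $\varphi(b)\in\N[v,v^{-1}]$ by \cite[14.4.13]{L93}. Its value at $v=1$ does not depend on the order of the $i_a$, because the $r_i$ specialize to commuting derivations. Some order gives a nonzero result, so $\varphi(b)\ne0$ for every $b$. Hence $\sum_b(c_b-\ov{c_b})\varphi(b)$ is strictly negative for real $v>1$, a contradiction.
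\end{proof}

\end{document}
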